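\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\cP{\mathcal{P}}
\def\cL{\mathcal{L}}
\def\Fix{\mathrm{Fix}}
\def\Sym{\mathrm{Sym}}
\def\Alt{\mathrm{Alt}}
\def\Aut{\mathrm{Aut}}

\title{Fixed element structures and the number of automorphisms of a generalised polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the number of automorphisms of a finite projective plane is bounded by a polynomial in its order. This removes the factor $\log\log s$ from the exponent in the classical bound $s^{O(\log\log s)}$ for planes of order~$s$. The same conclusion holds for all finite thick generalised quadrangles, hexagons and octagons. Moreover, in each of these geometries a collineation is determined by its effect on a set of points of absolutely bounded size. The proof combines an eigenvalue estimate for fixed element structures with a new theorem on permutation groups whose fixed point sets grow rapidly along chains.
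\end{abstract}

\section{Introduction}

Generalised polygons are rather rigid objects. Two elements which are not opposite are joined by a unique shortest path, and so an automorphism which fixes a few elements is forced to fix many more. It is natural to ask how far this rigidity limits the size of the automorphism group. For the finite Moufang polygons the answer can be read off from the orders of the groups of Lie type: the Desarguesian plane of order $s$, for example, has about $s^8$ linear collineations. However there are large supplies of non-Moufang planes and quadrangles, with no classification in sight, and a general bound has to be extracted from the axioms.

For projective planes there is a classical argument. By Bruck's theorem \cite{Bruck} a proper subplane of a plane of order $s$ has order at most $\sqrt{s}$. Starting from a quadrangle and adjoining one point at a time, one therefore generates the whole plane after at most $\log_2\log_2 s$ steps, and so the plane has at most $s^{O(\log\log s)}$ automorphisms. This is the argument behind Miller's 1978 isomorphism test for planes~\cite{Miller}. Whether the bound can be replaced by a polynomial is a question usually attributed to Babai (see \cite{Babai95} for the surrounding circle of problems). In the wider class of Steiner $2$-designs on $v$ points, Babai \& Wilmes \cite{BW} and Chen, Sun \& Teng \cite{CST} obtained the bound $v^{O(\log v)}$, and the projective spaces over $\mathbb{F}_2$ show that this cannot be improved there. For arbitrary planes we know of no improvement on the order of magnitude $\log\log s$ of the exponent.

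In this paper we answer the question affirmatively, for all finite thick generalised $n$-gons with $n\geq3$. No transitivity or other hypothesis on the group is made. In fact we show that there is a set of points of \emph{bounded} size which is fixed pointwise by no nontrivial collineation.

The geometric step has a point of contact with the work of Parkinson, Temmermans \& Van Maldeghem \cite{PTVM} on domestic automorphisms. They count the elements of a polygon according to the distance by which a collineation moves them, working outwards from the fixed element structure, and then test the counts against the eigenvalues of the polygon, in the tradition of Benson~\cite{Benson}. We consider arbitrary groups of collineations. We need only the first layer of the count, and we use the size of the eigenvalues where they use integrality. (Bounding fixed points by means of the second eigenvalue is also an idea of Babai \cite{Babai14}, for strongly regular graphs, and for a single collineation of a quadrangle good bounds are given in~\cite{BPP}.) The outcome is that, once a few chambers have been fixed, a fixed element structure has size at most a fixed power $\kappa<1$ of the size of any larger one. We call a permutation group with this property \emph{sparse}.

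Used directly, sparseness gives back the exponent $\log\log$, because each new base point may have an orbit almost as large as the polygon. The main new observation is that in a nilpotent group the next base point can usually be chosen with an orbit no larger than the \emph{current} fixed element structure. The costs of the successive steps then form a geometric series. Standard group theory carries the resulting bound over to groups without large alternating composition factors. The remaining factors are removed by combining the counting method for bases of \cite{CK,LS} with a theorem of Kempe, Pyber \& Shalev \cite{KPS} on minimal degrees. The classification of finite simple groups is used in these last two steps, but not for soluble groups.

Section~\ref{sect:2} contains the definitions and the statements of our results. In Section~\ref{sect:3} we study fixed element structures. Sparse nilpotent and soluble groups are treated in Section~\ref{sect:4}, and arbitrary sparse groups in Section~\ref{sect:5}. In Section~\ref{sect:6} we return to polygons and complete the proofs. The eigenvalue inequality is derived in Appendix~\ref{app:A}.

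\section{Definitions and statement of results}\label{sect:2}

\subsection{Definitions}

All groups and geometries are finite, and $n\geq 3$ throughout.

\begin{defn}
A \emph{generalised $n$-gon} is a geometry $\Gamma$, with point set $\cP$ and line set $\cL$, whose incidence graph has diameter $n$ and girth $2n$. It is \emph{thick} if all vertices of this graph have valency at least~$3$.
\end{defn}

A \emph{chamber} is an incident point-line pair, an \emph{apartment} is a cycle of length $2n$ in the incidence graph, and elements at distance $n$ are \emph{opposite}. An \emph{automorphism} is an automorphism of the incidence graph, and it is a \emph{collineation} if it preserves $\cP$. The collineations form a subgroup of index at most $2$ in the automorphism group. If $K$ is a group of collineations then its \emph{fixed element structure} $\Gamma_K$ consists of the points and lines fixed by every element of~$K$.

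We recall some standard facts (see \cite[Chapter~1]{HVM}). A thick generalised $n$-gon has \emph{parameters} $(s,t)$, meaning that there are $s+1$ points on each line and $t+1$ lines on each point. By Feit \& Higman \cite{FH} we have $n\in\{3,4,6,8\}$. The case $n=3$ is that of projective planes, where $s=t$ is the \emph{order}. In all cases $s\leq t^3$ and $t\leq s^3$, by \cite{Higman,HR}. We write $v=|\cP|$, and we write
\[
c=|\cP|(t+1)=|\cL|(s+1)
\]
for the number of chambers. It equals $(s+1)(s^2+s+1)$ if $n=3$, and it equals $(s+1)(t+1)(1+st+\cdots+(st)^{n/2-1})$ if $n$ is even. With $u=\min\{s,t\}$ it follows that
\begin{equation}\label{eq:size}
c\leq\big((s+1)(t+1)\big)^4\leq (u+1)^{16}.
\end{equation}

Let $G\leq\Sym(\Omega)$. We write $\Fix(K)$ for the set of common fixed points of a subgroup $K$, and $G_{(\Phi)}$ for the pointwise stabiliser of $\Phi\subseteq\Omega$. The set $\Phi$ is a \emph{base} if $G_{(\Phi)}=1$. A group with a base of size $b$ has order at most $|\Omega|^b$.

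\begin{defn}
Let $G\leq\Sym(\Omega)$ and $0<\kappa<1$. A subset of $\Omega$ is \emph{closed} if it equals $\Fix(K)$ for some $K\leq G$. The group $G$ is \emph{$\kappa$-sparse} if
\[
|\Phi|\leq|\Psi|^{\kappa}\qquad\text{for all closed sets $\Phi\subsetneq\Psi$.}
\]
\end{defn}

Subgroups of $\kappa$-sparse groups are $\kappa$-sparse. Since $\Omega$ is closed, a nontrivial element of a $\kappa$-sparse group has at most $|\Omega|^\kappa$ fixed points. Note also that a closed set $\Phi$ satisfies $\Phi=\Fix(G_{(\Phi)})$.

\subsection{Statement of results}

Our main theorem is the following.

\begin{thm}\label{thm:main}
There is an absolute constant $B$ such that, for every finite thick generalised $n$-gon $\Gamma$ with $n\geq3$:
\begin{itemize}
\item[\emph{1.}] The collineation group of $\Gamma$ has a base consisting of at most $B$ chambers, and a base consisting of at most $2B$ points.
\item[\emph{2.}] If $\Gamma$ has $v$ points then it has at most $v^{2B+1}$ automorphisms.
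\end{itemize}
\end{thm}

Both hypotheses on $\Gamma$ are needed: digons ($n=2$) and grids (which are non-thick quadrangles) admit direct products of full symmetric groups. For planes we record explicit constants, without trying to optimise them.

\begin{thm}\label{thm:planes}
A projective plane with $v$ points has at most $v^{349}$ collineations, and its collineation group has a base of at most $589$ points.
\end{thm}

Bases of bounded size are in fact abundant, and the bound for projective planes passes to the geometries which are built from them.

\begin{cor}\label{cor:random}
There is an absolute constant $B'$ with the following property. In a finite thick generalised $n$-gon with $c$ chambers, $B'$ independent uniformly random chambers form a base for the collineation group with probability at least $1-1/c$.
\end{cor}

\begin{cor}\label{cor:affine}
An affine plane or an inversive plane of order $s$ has at most $(s^2+s+1)^{350}$ automorphisms.
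\end{cor}

Theorem~\ref{thm:main} is obtained by joining two results. The first (Section~\ref{sect:3}) is geometric.

\begin{thm}\label{thm:geom}
There is an absolute constant $\kappa_0<1$ such that, for every finite thick generalised $n$-gon $\Gamma$ with $c$ chambers:
\begin{itemize}
\item[\emph{1.}] A nontrivial collineation fixes at most $c^{\kappa_0}$ chambers.
\item[\emph{2.}] There is a set of $2n$ chambers whose pointwise stabiliser in the collineation group is $\kappa_0$-sparse on the set of all chambers.
\end{itemize}
\end{thm}

The second (Sections~\ref{sect:4} and~\ref{sect:5}) makes no reference to geometry.

\begin{thm}\label{thm:sparse}
Let $G$ be a $\kappa$-sparse permutation group of degree $N\geq 2$, and let $a=1/(1-\kappa)$. Then
\[
|G|\leq N^{\lceil 25a^2\rceil+40a},
\]
and $G$ has a base of size at most $\lceil 25a^2\rceil+\lceil 40a^2\rceil$.
\end{thm}

\begin{remark}
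The Desarguesian planes show that the exponent in Theorem~\ref{thm:planes} cannot be taken below~$4$. We do not know its true value. Nor do we claim that every plane is \emph{generated} by boundedly many points, since a base might lie in a proper subplane. For this reason our results do not by themselves improve Miller's isomorphism test.
\end{remark}

\section{Fixed element structures}\label{sect:3}

Our goal in this section is Theorem~\ref{thm:geom}. Let $\Gamma$ be a thick generalised $n$-gon with parameters $(s,t)$ and $c$ chambers, and let $u=\min\{s,t\}$. For $X\subseteq\cP$ and $Y\subseteq\cL$, let $e(X,Y)$ be the number of chambers with point in $X$ and line in~$Y$.

Call the pair $(X,Y)$ \emph{locally convex} if every line incident with two points of $X$ lies in $Y$, and every point incident with two lines of $Y$ lies in~$X$. Call it \emph{proper} if $(X,Y)\neq(\cP,\cL)$. A proper locally convex pair has both $X\neq\cP$ and $Y\neq\cL$, because either equality implies the other.

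The fixed points and fixed lines of any group of collineations form a locally convex pair. For a single collineation, $e(\cP\setminus X,Y)$ is then the number of points moved along a fixed line, and $e(X,\cL\setminus Y)$ is the dual number. These are the quantities $|\cP_2^1|$ and $|\cL_2^1|$ of \cite[Section~5]{PTVM}. The next lemma compares them with the values allowed by the eigenvalues.

\begin{lemma}\label{lem:count}
Suppose that $u\geq16$. If $(X,Y)$ is proper and locally convex then $e(X,Y)\leq 2c/(u+1)$.
\end{lemma}

\begin{proof}
Let $\alpha=|X|/|\cP|$ and $\beta=|Y|/|\cL|$, so that $\alpha,\beta<1$. Define $D$ by $e(X,Y)=(\alpha\beta+D)c$. Exactly $\alpha c$ chambers have their point in $X$, and so
\[
e(X,\cL\setminus Y)=\big(\alpha(1-\beta)-D\big)c.
\]
A line outside $Y$ carries at most one point of $X$. Hence the left hand side is at most $|\cL\setminus Y|=(1-\beta)c/(s+1)$. This inequality and its dual give
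\[
D\geq(1-\beta)\Big(\alpha-\frac1{s+1}\Big)\qquad\text{and}\qquad D\geq(1-\alpha)\Big(\beta-\frac1{t+1}\Big).
\]
Suppose that $\alpha$ and $\beta$ both exceed $2/(u+1)$. Then $D>\alpha(1-\beta)/2>0$ and $D>\beta(1-\alpha)/2>0$, and so
\[
D^2>\tfrac14\,\alpha(1-\alpha)\beta(1-\beta).
\]
Since $4/(u+1)<1/4$ this contradicts Proposition~\ref{prop:mixing}. Therefore $\min\{\alpha,\beta\}\leq2/(u+1)$, and the lemma follows from $e(X,Y)\leq\min\{\alpha,\beta\}\,c$.
\end{proof}

\begin{prop}\label{prop:power}
There is an absolute constant $\kappa_0<1$ such that $e(X,Y)\leq c^{\kappa_0}$ for every proper locally convex pair $(X,Y)$ in every thick generalised $n$-gon.
\end{prop}

\begin{proof}
If $u\geq16$ then $2\leq(u+1)^{1/4}$, and so Lemma~\ref{lem:count} and~(\ref{eq:size}) give
\[
e(X,Y)\leq c\,(u+1)^{-3/4}\leq c^{61/64}.
\]
If $u\leq15$ then $c\leq2^{64}$ by~(\ref{eq:size}), and $e(X,Y)\leq c-1$ because $X\neq\cP$. Thus we may take $\kappa_0$ to be the largest of $61/64$ and the finitely many numbers $\log(j-1)/\log j$ with $2\leq j\leq2^{64}$.
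\end{proof}

To apply Proposition~\ref{prop:power} inside a fixed element structure we need that structure to be a thick polygon. This is arranged by the following well known device. Choose an apartment $\Sigma$, and for each of its $2n$ elements $x$ choose an element $x'\notin\Sigma$ incident with~$x$. Let $\mathcal{F}$ be the set of the $2n$ chambers $\{x,x'\}$.

\begin{lemma}\label{lem:frame}
If a group $K$ of collineations fixes each chamber of $\mathcal{F}$ then $\Gamma_K$ is a thick generalised $n$-gon.
\end{lemma}

\begin{proof}
Elements at distance less than $n$ are joined by a unique geodesic, and so if they lie in $\Gamma_K$ then so does the geodesic. Also $\Sigma\subseteq\Gamma_K$, and each element of $\Sigma$ has at least three neighbours in~$\Gamma_K$.

Let $y\in\Gamma_K$, and let $x$ be an element of $\Sigma$ furthest from~$y$. Both neighbours of $x$ in $\Sigma$ are closer to $y$ than $x$ is. Hence there are two geodesics from $x$ to $y$, and so $x$ is opposite~$y$. Let $x_1,x_2,x_3$ be distinct neighbours of $x$ in $\Gamma_K$. Each is at distance $n-1$ from $y$, and so the geodesic from $x_i$ to $y$ lies in $\Gamma_K$. The three neighbours of $y$ on these geodesics are distinct, for otherwise one of them would be joined to $x$ by two geodesics of length $n-1$. Thus every element of $\Gamma_K$ has at least three neighbours in $\Gamma_K$.

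Now let $y,z\in\Gamma_K$ be opposite. A neighbour of $y$ in $\Gamma_K$ is at distance $n-1$ from $z$, and so $y$ and $z$ are joined by a path of length $n$ in $\Gamma_K$. Therefore $\Gamma_K$ has diameter~$n$. It contains $\Sigma$, and so it has girth~$2n$.
\end{proof}

\begin{proof}[Proof of Theorem~\emph{\ref{thm:geom}}]
The first statement is Proposition~\ref{prop:power}, applied to the fixed points and lines of the collineation.

For the second, let $G$ be the pointwise stabiliser of $\mathcal{F}$ in the collineation group. It acts faithfully on the chambers. Let $\Phi\subsetneq\Psi$ be closed sets, say the sets of chambers fixed by the subgroups $K$ and $H$ of~$G$. By Lemma~\ref{lem:frame} these are the chamber sets of the thick $n$-gons $\Gamma_K$ and $\Gamma_H$. Every element of $\Gamma_K$ lies in a chamber of $\Gamma_K$, and so $\Gamma_K\subsetneq\Gamma_H$. The points and lines of $\Gamma_K$ form a locally convex pair in $\Gamma$, and hence a proper locally convex pair in $\Gamma_H$. Applying Proposition~\ref{prop:power} to the polygon $\Gamma_H$ gives $|\Phi|\leq|\Psi|^{\kappa_0}$.
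\end{proof}

\section{Sparse nilpotent and soluble groups}\label{sect:4}

We now turn to Theorem~\ref{thm:sparse}. In this section and the next, $\Omega$ is a set of size $N\geq2$, the number $\kappa$ is fixed, and $a=1/(1-\kappa)$. The following lemma is the source of the improvement over the classical argument.

\begin{lemma}\label{lem:step}
Let $H\leq\Sym(\Omega)$ be nilpotent, and let $\Phi\subseteq\Omega$ be a subset which is not $H$-invariant. Then there exist $h\in H$ and $y\in\Phi^h\setminus\Phi$ such that the orbit of $y$ under $H_{(\Phi)}$ has size at most $|\Phi|$.
\end{lemma}

\begin{proof}
Let $L$ be the setwise stabiliser of $\Phi$ in $H$. It is a proper subgroup of a nilpotent group, and so there exists $h\in N_H(L)\setminus L$. The set $\Phi^h$ differs from $\Phi$ and has the same size, and so we may choose $y\in\Phi^h\setminus\Phi$. The setwise stabiliser of $\Phi^h$ is $L^h=L$, which contains $H_{(\Phi)}$. Hence the orbit of $y$ under $H_{(\Phi)}$ is contained in~$\Phi^h$.
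\end{proof}

\begin{prop}\label{prop:nilpotent}
A nilpotent $\kappa$-sparse group $H\leq\Sym(\Omega)$ has order at most $N^a$.
\end{prop}

\begin{proof}
Here `closed' and `invariant' refer to $H$. We construct a chain of closed sets
\[
\Fix(H)=\Phi_0\subsetneq\Phi_1\subsetneq\cdots\subsetneq\Phi_r=\Omega.
\]
Write $K_i=H_{(\Phi_i)}$. Given $\Phi_i\neq\Omega$, choose a point $y_i\notin\Phi_i$ as follows.
\begin{itemize}
\item[(1)] If $\Phi_i$ is not invariant, take the point given by Lemma~\ref{lem:step}.
\item[(2)] If $\Phi_i$ is invariant, let $\Psi_i$ be minimal among the invariant closed sets properly containing $\Phi_i$, and take any $y_i\in\Psi_i\setminus\Phi_i$.
\end{itemize}
Let $\Phi_{i+1}$ be the fixed point set of the stabiliser of $y_i$ in $K_i$. This stabiliser is then $K_{i+1}$. The index $|K_i:K_{i+1}|$ is the size of the $K_i$-orbit of $y_i$, and so it is at most $|\Phi_i|$ in case (1) and at most $|\Psi_i|$ in case~(2).

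We claim that in case (2) the set $\Psi_i$ is the next invariant member of the chain after $\Phi_i$. Observe first that if a closed set $\Psi$ contains $\Phi_j$ and $y_j$ then $H_{(\Psi)}\leq K_{j+1}$, and so $\Phi_{j+1}\subseteq\Psi$. In particular $\Phi_{i+1}\subseteq\Psi_i$. If $\Phi_j\subseteq\Psi_i$ and $\Phi_j$ is not invariant, then $y_j$ lies in an $H$-translate of $\Phi_j$, and hence in $\Psi_i$. Thus $\Phi_{j+1}\subseteq\Psi_i$ as well. So the next invariant member of the chain is contained in $\Psi_i$, and by minimality it equals~$\Psi_i$.

Since $\Phi_0$ and $\Phi_r$ are invariant, it follows that each of $\Phi_1,\ldots,\Phi_r$ is used exactly once in our bounds for the indices: a non-invariant member in case (1), and an invariant member in case~(2). By sparseness $|\Phi_i|\leq N^{\kappa^{r-i}}$. As $K_0=H$ and $K_r=1$, we conclude that
\[
|H|=\prod_{i=0}^{r-1}|K_i:K_{i+1}|\leq\prod_{i=1}^{r}|\Phi_i|\leq N^{1+\kappa+\kappa^2+\cdots}=N^a.\qedhere
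\]
\end{proof}

\begin{cor}\label{cor:soluble}
A soluble $\kappa$-sparse group $S\leq\Sym(\Omega)$ has order at most $N^{13a/4}$.
\end{cor}

\begin{proof}
Let $F$ be the Fitting subgroup of $S$, and let $V$ be the quotient of $F$ by the Frattini subgroup of~$S$. By a theorem of Gasch\"utz, $V$ is a faithful completely reducible module for $S/F$, possibly of mixed characteristic. The theorem of P\'alfy \cite{Palfy} and Wolf \cite{Wolf} says that a soluble group acting faithfully and completely reducibly on a finite module $V$ has order at most $|V|^{9/4}$ (see \cite[\S1 and \S3]{MW} for both results). Hence $|S|\leq|F|^{13/4}$, and Proposition~\ref{prop:nilpotent} applies to~$F$.
\end{proof}

\section{Sparse groups in general}\label{sect:5}

We first deal with groups having no large alternating composition factors, by a standard use of the Frattini argument. For a simple group $T$, abelian or not, let $\sigma(T)$ be the largest order of a Sylow subgroup of~$T$.

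\begin{lemma}\label{lem:frattini}
A group $M$ with composition factors $T_1,\ldots,T_k$ has a soluble subgroup of order at least $\sigma(T_1)\cdots\sigma(T_k)$.
\end{lemma}

\begin{proof}
We use induction on $|M|$. Let $L\cong T^j$ be a minimal normal subgroup, with $T$ simple, and let $P$ be a Sylow subgroup of $L$ of order $\sigma(T)^j$. Let $E/L$ be the soluble subgroup of $M/L$ provided by the induction hypothesis. By the Frattini argument $E=LN_E(P)$.

Choose $S\leq N_E(P)$ minimal subject to $E=LS$. If a maximal subgroup $S_1$ of $S$ did not contain $S\cap L$ then we would have $E=LS_1$. Thus $S\cap L$ lies in the Frattini subgroup of $S$, and so it is nilpotent. Since $S/(S\cap L)\cong E/L$, the group $S$ is soluble. It normalises $P$, and so $PS$ is a soluble subgroup of order at least $|P|\,|E/L|$.
\end{proof}

\begin{prop}\label{prop:restricted}
Let $M\leq\Sym(\Omega)$ be $\kappa$-sparse, with no composition factor isomorphic to $\Alt(m)$ for any $m\geq7$. Then $|M|\leq N^{65a/4}$.
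\end{prop}

\begin{proof}
By the classification of finite simple groups, each composition factor $T$ of $M$ is cyclic, of Lie type, or sporadic (the groups $\Alt(5)$ and $\Alt(6)$ being of Lie type). In each case $|T|\leq\sigma(T)^5$. For the groups of Lie type this is immediate from the order formulae, using the Sylow subgroup for the defining characteristic. For the sporadic groups and the Tits group it is read off from their orders \cite{atlas}. By Lemma~\ref{lem:frattini} there is therefore a soluble subgroup $S$ with $|M|\leq|S|^5$, and the result follows from Corollary~\ref{cor:soluble}.
\end{proof}

No such inequality holds uniformly for the alternating groups, and using Lemma~\ref{lem:frattini} for them would bring back the factor $\log\log N$. Instead we collect them in a permutation representation of logarithmic degree.

\begin{lemma}\label{lem:action}
Let $G\leq\Sym(\Omega)$ be $\kappa$-sparse and insoluble. Then $G$ acts on a set $\Lambda$ of size $\ell\geq1$, with kernel $M$, in such a way that
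\[
2^{\ell}\leq N^{4a}\qquad\text{and}\qquad|M|\leq N^{65a/4}.
\]
\end{lemma}

\begin{proof}
Let $R$ be the soluble radical of $G$. The socle of $G/R$ is a direct product $T_1\times\cdots\times T_k$ of nonabelian simple groups, with $k\geq1$, and its centraliser in $G/R$ is trivial. Call $i$ \emph{large} if $T_i\cong\Alt(m)$ with $m\geq7$. In this case let $\Lambda_i$ be the set of subgroups of index $m$ in $T_i$. These are the $m$ point stabilisers, and $\Aut(T_i)\cong\Sym(m)$ permutes them faithfully. If $i$ is not large, let $\Lambda_i=\{T_i\}$. Then $G$ acts by conjugation on $\Lambda=\Lambda_1\cup\cdots\cup\Lambda_k$.

Each $T_i$ has a $2$-subgroup of order at least $2^{|\Lambda_i|/4}$. If $i$ is not large this is because $|T_i|$ is even. If $i$ is large, take a direct product of $\lfloor m/4\rfloor$ four-groups, and note that $2\lfloor m/4\rfloor\geq(m-3)/2\geq m/4$. Hence a Sylow $2$-subgroup of $G$ has order at least $2^{\ell/4}$, and Proposition~\ref{prop:nilpotent} gives the first inequality.

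The kernel $M$ contains $R$, normalises every $T_i$, and centralises $T_i$ when $i$ is large. Thus $M/R$ embeds in the product of the groups $\Aut(T_i)$ with $i$ not large, and it contains the product of the corresponding groups $T_i$. Outer automorphism groups of simple groups are soluble (the Schreier conjecture, a consequence of the classification). So these $T_i$ are the only nonabelian composition factors of $M$, and Proposition~\ref{prop:restricted} gives the second inequality.
\end{proof}

The next lemma is the counting argument of \cite{CK,LS}. We shall apply it to a set which is in general not a subgroup.

\begin{lemma}\label{lem:avoid}
Let $G\leq\Sym(\Omega)$ be $\kappa$-sparse, and let $X\subseteq G\setminus\{1\}$ satisfy $|X|<N^{d}$ with $d>0$. Then there is a set of at most $\lceil ad\rceil$ points of $\Omega$ whose pointwise stabiliser is disjoint from~$X$.
\end{lemma}

\begin{proof}
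Let $b=\lceil ad\rceil$, so that $d\leq(1-\kappa)b$. Each element of $X$ fixes at most $N^{\kappa b}$ of the $N^b$ ordered $b$-tuples of points, and $|X|N^{\kappa b}<N^b$.
\end{proof}

Finally we need the following result of Kempe, Pyber \& Shalev.

\begin{thm}[{\cite[Theorem~A]{KPS}}]\label{thm:KPS}
Let $K\leq\Sym(\ell)$. If every nontrivial element of $K$ moves at least $\log_2\ell$ points then $|K|\leq2^{10\ell}$.
\end{thm}

\begin{proof}[Proof of Theorem~\emph{\ref{thm:sparse}}]
If $G$ is soluble then both statements follow from Corollary~\ref{cor:soluble} and Lemma~\ref{lem:avoid}, with $X=G\setminus\{1\}$. So suppose that $G$ is insoluble, and let $\Lambda$, $\ell$ and $M$ be as in Lemma~\ref{lem:action}.

Let $X$ be the set of nontrivial elements of $G$ which move at most $\log_2\ell$ points of~$\Lambda$. In particular $X$ contains $M\setminus\{1\}$. For $0\leq j\leq\ell$, the number of permutations of $\Lambda$ moving at most $j$ points is at most $\binom{\ell}{j}j!\leq\ell^j$. Since $(\log_2\ell)^2\leq2\ell$, we obtain
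\[
|X|<|M|\,\ell^{\log_2\ell}\leq|M|\,2^{2\ell}\leq N^{65a/4+8a}\leq N^{25a}.
\]
By Lemma~\ref{lem:avoid} there is a set $\Delta\subseteq\Omega$ of size at most $\lceil25a^2\rceil$ such that $K=G_{(\Delta)}$ is disjoint from~$X$. Thus $K$ acts faithfully on $\Lambda$, and each of its nontrivial elements moves more than $\log_2\ell$ points of~$\Lambda$. Theorem~\ref{thm:KPS} now gives
\[
|K|\leq2^{10\ell}\leq N^{40a}.
\]
The bound on $|G|$ follows, since $|G:K|\leq N^{|\Delta|}$. A second application of Lemma~\ref{lem:avoid}, to the set $K\setminus\{1\}$, yields a base for $K$ of size at most $\lceil40a^2\rceil$. Its union with $\Delta$ is a base for~$G$.
\end{proof}

\section{Bases in generalised polygons}\label{sect:6}

It remains to assemble the results stated in Section~\ref{sect:2}.

\begin{proof}[Proof of Theorem~\emph{\ref{thm:main}}]
Let $a=1/(1-\kappa_0)$ and $B=16+\lceil25a^2\rceil+\lceil40a^2\rceil$. By Theorem~\ref{thm:geom} there are $2n\leq16$ chambers whose pointwise stabiliser is $\kappa_0$-sparse on chambers. Adjoining the base given by Theorem~\ref{thm:sparse}, we obtain a base of at most $B$ chambers for the collineation group.

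Replace each of these chambers $\{p,L\}$ by $p$ and a second point of~$L$. A collineation fixing both points fixes the chamber, and so we obtain a base of at most $2B$ points. Hence there are at most $v^{2B}$ collineations, and at most $2v^{2B}\leq v^{2B+1}$ automorphisms.
\end{proof}

\begin{proof}[Proof of Theorem~\emph{\ref{thm:planes}}]
Let $G$ be the group of collineations fixing four given points, no three of them collinear, and consider its action on the $v$ points. The fixed element structure of every subgroup of $G$ is a subplane. Thus closed sets $\Phi\subsetneq\Psi$ are the point sets of a pair of nested subplanes, of orders $r\geq2$ and $r'$ say. By Bruck's theorem \cite{Bruck} we have $r'\geq r^2$. Since $r^2+r+1\leq3(r^2-r+1)\leq(r^2-r+1)^2$, it follows that
\[
|\Phi|^3\leq(r^2+r+1)^2(r^2-r+1)^2=(r^4+r^2+1)^2\leq|\Psi|^2.
\]
So $G$ is $\frac23$-sparse, and Theorem~\ref{thm:sparse} applies with $a=3$. It gives $|G|\leq v^{225+120}$, and a base of size at most $225+360$. Taking the four original points into account, we obtain the numbers $349$ and~$589$.
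\end{proof}

\begin{proof}[Proof of Corollary~\emph{\ref{cor:random}}]
By Theorem~\ref{thm:main} there are at most $c^B$ collineations. By Theorem~\ref{thm:geom} a given nontrivial collineation fixes $B'$ random chambers with probability at most $c^{-(1-\kappa_0)B'}$. It therefore suffices to take $B'\geq(B+1)/(1-\kappa_0)$.
\end{proof}

\begin{proof}[Proof of Corollary~\emph{\ref{cor:affine}}]
The automorphism group of an affine plane of order $s$ embeds in the collineation group of its projective closure, which has $s^2+s+1$ points. An inversive plane of order $s$ has $s^2+1$ points, and the stabiliser of a point acts faithfully on the derived affine plane. Now apply Theorem~\ref{thm:planes}.
\end{proof}

\appendix

\section{The eigenvalue inequality}\label{app:A}

Let $\Gamma$ be a thick generalised $n$-gon with parameters $(s,t)$ and $c$ chambers, and let $W$ be its $\cP\times\cL$ incidence matrix. Then $W^{\mathsf T}W=A_1+(s+1)I$, where $A_1$ is the adjacency matrix of the line graph. The all-one vector $\mathbf{1}$ spans the eigenspace of $W^{\mathsf T}W$ for the eigenvalue $(s+1)(t+1)$. The other eigenvalues are as follows (see \cite{FH}, or the tables in \cite[Appendix~A]{PTVM} for even $n$).
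\[
\begin{array}{|c||l|}
\hline
n=3& s\\ \hline
n=4& 0,\ \ s+t\\ \hline
n=6& 0,\ \ s+t\pm\sqrt{st}\\ \hline
n=8& 0,\ \ s+t,\ \ s+t\pm\sqrt{2st}\\ \hline
\end{array}
\]
All of them are at most $2(s+t)$. The following is the resulting case of the mixing inequality for bipartite graphs (see Haemers \cite{Haemers}), and we include the short proof.

\begin{prop}\label{prop:mixing}
Let $X\subseteq\cP$ and $Y\subseteq\cL$, with $|X|=\alpha|\cP|$ and $|Y|=\beta|\cL|$. Write $e(X,Y)=(\alpha\beta+D)c$ and $u=\min\{s,t\}$. Then
\[
D^2\leq\frac{4}{u+1}\,\alpha(1-\alpha)\beta(1-\beta).
\]
\end{prop}

\begin{proof}
Write the characteristic vectors of $X$ and $Y$ as $\alpha\mathbf{1}+x$ and $\beta\mathbf{1}+y$. Then $x$ and $y$ are orthogonal to the respective all-one vectors, and
\[
\|x\|^2=\alpha(1-\alpha)|\cP|,\qquad\|y\|^2=\beta(1-\beta)|\cL|.
\]
Since $W$ has constant row sums and constant column sums, we have $e(X,Y)=\alpha\beta c+x^{\mathsf T}Wy$. By the Cauchy--Schwarz inequality and the table,
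\[
D^2c^2=(x^{\mathsf T}Wy)^2\leq2(s+t)\,\alpha(1-\alpha)\beta(1-\beta)\,|\cP|\,|\cL|.
\]
Finally $|\cP|\,|\cL|=c^2/((s+1)(t+1))$, and
\[
\frac{2(s+t)}{(s+1)(t+1)}\leq\frac2{s+1}+\frac2{t+1}\leq\frac4{u+1}.\qedhere
\]
\end{proof}

\end{document}
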